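\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Ph}{Ph}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Wel}{Wel}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\spn}{sp}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{A tropical calculation of Welschinger invariants beyond dimension two}
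\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shustin's correspondence theorem computes the Welschinger invariants of real toric Del Pezzo surfaces, for configurations of real and imaginary points, by means of plane tropical curves. We prove such a theorem for smooth projective toric varieties of any dimension and with any toric real structure. The signed count of real rational curves, averaged over the arguments of the points, tends to a count of tropical curves whose multiplicities are polynomials in the weights of Kontsevich's formality theorem. For threefolds with the standard real structure and orientable real part, the multiplicities are explicit integers. In the Fano case this gives a tropical formula for the Welschinger invariants with any number of imaginary points.
\end{abstract}

\maketitle

\section*{Introduction}

The number of real rational curves through a generic set of real and imaginary points depends on the position of the points, and one bounds it from below by counting the curves with signs. On toric Del Pezzo surfaces this count can be done tropically: by Mikhalkin's theorem \cite{Mi} if all the points are real, and by Shustin's theorem \cite[Theorem 3.1]{Sh1} in general. The aim of this paper is to remove the restriction to surfaces.

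\medskip\noindent{\bf Welschinger invariants.}
Let $X$ be a smooth projective real toric variety of dimension $n\ge2$, let $\beta$ be a curve class, and put $d=-K_X\beta$. We count real rational curves of class $\beta$ through $r$ real points and $s$ pairs of conjugate points, where
\begin{equation}\label{dim}
d+n-3=(n-1)m,\qquad m=r+2s\ge1 .
\end{equation}
For $n=2$ the sign of a curve is given by its solitary nodes \cite{W1}. For $n=3$ it is the spinor state \cite{W2}, which we recall in section \ref{sfr}.

A toric threefold with the standard real structure has orientable real part if and only if $K_X$ is divisible by two. The Fano threefolds of this kind are $\PP^3$, $(\PP^1)^3$, and $\PP^3$ blown up at a point. For them the sum of the spinor states does not depend on the generic configuration, and we denote it by $W_s(X,\beta)$. This is \cite[Theorem 0.1]{W2} if $r>0$; the classes excluded there contain no curve through a generic configuration. If $r=0$ and $\beta$ is not divisible by two, see \cite[Theorems 1.3 and 1.8]{So}. In higher dimensions, invariant signed counts with $r=0$ were constructed in \cite{Ge}.

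\medskip\noindent{\bf A tropical calculation in any dimension.}
Two difficulties appear when $n>2$. The sign of a curve is no longer a product over its singular points. Moreover, the number of real curves over a given tropical curve may depend on the arguments of the coordinates of the points. We therefore average over these arguments, which does not change an invariant count. The average is the integral of a differential form over a space of curves. In the tropical limit this integral concentrates on certain faces of a compactification, and no patchworking is needed.

The first main result, Theorem \ref{t1}, identifies the limit with a weighted count of tropical curves. It holds for every $X$, every toric real structure, and every sign that is a local degree of the evaluation map. The multiplicities are polynomials in Kontsevich's weights \cite{Ko}. For the standard real structure, only finitely many of these weights occur in a given dimension (Proposition \ref{p1}).

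The second main result, Theorem \ref{t2}, evaluates the multiplicities for threefolds with the standard real structure and orientable real part. In the Fano case it reads
\[
W_s(X,\beta)=\sum_\Gamma\ \sigma(\Gamma)\prod_B 2^{s_B-1}\,|\omega_B(u_1,\dots,u_{c(B)})| .
\]
Here $\Gamma$ runs over the simple tropical curves through $r+s$ generic points of $\R^3$ that satisfy a parity condition on each real edge, and $B$ runs over their imaginary branches. The sign $\sigma(\Gamma)$ and the factors are given by explicit determinants. For $n=2$ the same product is the absolute value of Shustin's non-zero multiplicities.

We do not evaluate the weights in closed form for $n\ge4$ or for non-standard real structures. We also do not claim that the contribution of an individual tropical curve is independent of the arguments.

\medskip\noindent{\bf Earlier work.}
For surfaces, Shustin's theorem has been extended to other real structures \cite{Sh2}, to other fields \cite{JMPR}, and to imaginary points on the toric boundary \cite{Bl,SS}; see also \cite{GMS}. In higher dimension the complex correspondence theorem is due to Nishinou and Siebert \cite{NS}. Arg\"uz and Bousseau \cite{AB} gave a real version for real constraints, with signs in dimension two. Brugall\'e and Mikhalkin \cite{BM} stated a floor diagram formula for $\PP^3$ and real points. Welschinger invariants of the three Fano threefolds above can be computed by non-tropical methods \cite{BG,CZ,Ng}. What is new here is the correspondence itself, for $n>2$ and in the presence of imaginary points.

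Several tools are borrowed. The compactification and the vanishing of angular integrals come from \cite{Ko}. The forms $\omega_B$ are those used for complex multiplicities by Mandel and Ruddat \cite{MR}. Integrals of arguments over halves of real curves appear in \cite{Mi2}. The link between Pin structures and orientations is due to \cite{FOOO,So}, and the reflection of a branch is the involution used in \cite{So}.

\medskip\noindent{\bf Organization of the material.}
Section \ref{s1} defines the tropical curves and their Welschinger numbers. Section \ref{s2} proves the general correspondence theorem. Section \ref{s3} computes spinor states, and section \ref{s4} contains the formula for threefolds and an example.

\section{Real tropical curves}\label{s1}

\subsection{Basic definitions and notation}
Let $N=\Z^n$ be the lattice of $X$ and $T=(\C^*)^n$ its torus. Let $v_\rho\in N$ be the primitive vectors of the rays, and $D_\rho$ the toric divisors. For $z\in\C^*$ and $v\in N$ we write $z^v=(z^{v^1},\dots,z^{v^n})$. Fix an involution $\tau$ of $N$ which preserves the fan, and give $X$ the real structure $t\mapsto\tau(\bar t)$. It is {\it standard} if $\tau=1$.

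Put $\Val(t)=-\log|t|$ and $\Ph(t)=t/|t|$, coordinate-wise. These maps identify $T$ with $\R^n\times(S^1)^n$ and $\R T$ with $N_+\times S$. Here $N_+\subset\R^n$ is the fixed space of $\tau$, and $S$ is a compact group. If $\tau=1$, then $S=\{\pm1\}^n$.

We assume that the numbers $d_\rho=D_\rho\beta$ are non-negative and $\tau$-invariant, and that
\begin{equation}\label{root}
r>0,\quad\text{or}\quad d_\rho\ \text{is odd for some}\ \rho\ \text{with}\ \tau v_\rho=v_\rho .
\end{equation}
This excludes curves with empty real part. Note that $\sum d_\rho=d$ and $\sum d_\rho v_\rho=0$.

\begin{definition}
A {\it type} is a finite tree $\Gamma$ with bounded edges and unbounded edges ({\it legs}), whose vertices and edges are declared real or imaginary, such that:
\begin{itemize}
\item the real vertices and edges form a subtree with at least one vertex;
\item an imaginary vertex has valency at least three, and a real vertex with $a$ real and $b$ imaginary edges has $a+2b\ge3$;
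\item $r$ real and $s$ imaginary legs, called {\it marks}, are numbered and carry the zero vector;
\item every other leg, called an {\it end}, carries a vector $v_\rho$, which is fixed by $\tau$ if the end is real;
\item the list of the vectors $v$ of the real ends and $v,\tau v$ of the imaginary ends contains each $v_\rho$ exactly $d_\rho$ times.
\end{itemize}
\end{definition}

One should view $\Gamma$ as the quotient of a tropical curve by the conjugation. Its imaginary edges correspond to the graph $G$ of \cite{Sh1}.

A {\it branch} at a vertex $V$ is a component of $\Gamma\setminus V$. It is {\it real} if its first edge is real, and {\it imaginary} if it contains nothing real. For such a branch $B$, let $r_B$ and $s_B$ be its numbers of real and imaginary marks. Let $u_B$ be the sum of the vectors of its ends, where in a real branch an imaginary end contributes $v+\tau v$.

A {\it real tropical curve} of type $\Gamma$ is given by the position $h\in N_+$ of one real vertex and by lengths $\ell_e>0$ of the bounded edges. The other positions are determined by $h(V')=h(V)+\ell_eu_B$, where $e=VV'$ is the first edge of a real or imaginary branch $B$ at $V$. The position of a mark is that of its vertex.

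\subsection{Rigid and simple curves}
The positions of the marks define a linear map
\[
A_\Gamma:\ \{(h,\ell)\}\longrightarrow N_+^r\times(\R^n)^s .
\]
A curve {\it passes through} $q$ if $A_\Gamma(h,\ell)=q$. It is {\it rigid} if $A_\Gamma$ is an isomorphism. The curves of a rigid type then fill an open cone $K_\Gamma$ in the target. For $J\subset\{1,\dots,s\}$, let $q^J$ be obtained from $q$ by applying $\tau$ to the imaginary points with indices in $J$. We call $q$ {\it generic} if no $q^J$ lies on the boundary of one of the finitely many cones $K_\Gamma$.

In the rest of this section $\tau=1$ and $\Gamma$ is rigid. For a branch $B$ at a real vertex $V$ put
\[
c(B)=n\cdot\#\{\text{marks of }B\}-\#\{\text{bounded edges of }B\}.
\]
Let $A_B$ be the integer matrix which expresses the positions of the marks of $B$, relative to $V$, through the lengths in $B$. By rigidity $A_B$ is injective, and
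\begin{equation}\label{codim}
c(B)\ge0,\qquad \sum_{B\ \text{at}\ V}c(B)=n .
\end{equation}
For an imaginary branch $B$, define an exterior form of degree $c=c(B)$ on $\R^n$, up to sign, by
\[
\omega_B(x_1,\dots,x_c)=\det(\hat x_1,\dots,\hat x_c,A_B),\qquad \hat x=(x,\dots,x)\in(\R^n)^{s_B}.
\]
It is non-zero and decomposable. Its contraction with $u_B$ vanishes, since a bounded first edge has the column $\hat u_B$. For example, $\omega_B=\det$ if $B$ is a mark. If $B$ is an end with vector $v$ and a mark attached to it, then $\omega_B=\pm\det(v,\cdot,\dots,\cdot)$.

\begin{definition}
A rigid curve is {\it simple} if its imaginary vertices are trivalent and every real vertex has either
\begin{itemize}
\item three real branches and no imaginary one, or
\item one imaginary branch $B$, with $c(B)\ge1$, and $c(B)+1$ real branches.
\end{itemize}
For a simple curve we put
\[
\mu(\Gamma)=\prod_B2^{s_B-1}\,|\omega_B(u_1,\dots,u_{c(B)})| .
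\]
Here $B$ runs over the imaginary branches at real vertices, and the $u_j$ are the vectors of all but one of the real branches at the same vertex. The choice of the omitted branch does not matter, since the real vectors add up to $-2u_B$.
\end{definition}

By (\ref{codim}), a real mark of a simple curve lies at a vertex of the first kind, and no two marks share a real vertex. Looking at an extreme real vertex, we see that a simple curve has a real end.

\subsection{The Welschinger number of a tropical curve in $\R^3$}\label{swel}
Let $n=3$, and let $\R X$ be orientable. Then there is a linear form $\lambda:N/2N\to\Z/2$ with $\lambda(v_\rho)=1$ for all $\rho$. We number the four elements of $\lambda^{-1}(1)$ by $1,\dots,4$ and call the residue of $v_\rho$ its {\it colour}. Take anticommuting symbols $\gamma_1,\dots,\gamma_4$ with $\gamma_i^2=-1$, and put $\gamma=\gamma_1\gamma_2\gamma_3\gamma_4$.

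Let $\Gamma$ be simple with $\mu(\Gamma)\ne0$. Choose a real end as the {\it root}. The real branches at a real vertex which do not contain the root are its {\it children}; there are one, two, or three of them. Order the children at each vertex. This orders all the real legs, the root being put last. We need three quantities.

\smallskip
(i) The ordered product of the $\gamma_i$ over the colours of the real ends equals $\eps\gamma^\delta$, with $\eps=\pm1$ and $\delta\in\{0,1\}$. Indeed, the colours add up to zero.

(ii) Let $\kappa$ be the sum, over the vertices with three children, of the number of real legs in the middle child minus one.

(iii) A vertex with two children separates two consecutive real legs. Enumerate the real vertices $V_1,\dots,V_\nu$ as follows: first those with two children, in the order of the legs they separate, and then the others in any order. Put $\omega_V=\det$ if $V$ carries a real mark, and $\omega_V=1$ for the other vertices without an imaginary branch. If $V$ has an imaginary branch $B$ and children with vectors $u_1,\dots,u_c$, choose $\omega_V=\pm\omega_B$ so that
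\begin{equation}\label{norm}
(-1)^{c(c+1)/2}\,\omega_V(u_1,\dots,u_c)>0 .
\end{equation}
Write the length of the edge leading from $V_i$ away from the root to $V_j$ as $\eta_i-\eta_j$, with $\eta_1=0$. Each $h(V_i)$ is then a linear function of $h(V_1)=(x,y,z)$ and $\eta_2,\dots,\eta_\nu$. Define $D$ by
\[
h(V_1)^*\omega_{V_1}\wedge\dots\wedge h(V_\nu)^*\omega_{V_\nu}
=D\;dx\wedge dy\wedge dz\wedge d\eta_2\wedge\dots\wedge d\eta_\nu .
\]

\smallskip
Up to sign, $D$ is the determinant of $A_\Gamma$. We set
\begin{equation}\label{sigma}
\sigma(\Gamma)=(-1)^{r(r-1)/2+\kappa}\;\eps\,\sign D .
\end{equation}

Now let $B$ be a child of a real vertex, or the whole of $\Gamma$ without the root. Let $d_i(B)$ be its number of ends of colour $i$, imaginary ends being counted twice, and put $d_B=\sum_id_i(B)$. Consider the condition
\begin{equation}\label{par}
\sum_{i=1}^4\binom{d_i(B)}2\equiv(d_B+1)(r_B+1)\pmod2 .
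\end{equation}

\begin{definition}
The {\it Welschinger number} of a rigid curve is $\Wel(\Gamma)=\sigma(\Gamma)\mu(\Gamma)$ if $\Gamma$ is simple, $\mu(\Gamma)\ne0$, and (\ref{par}) holds for all such $B$. Otherwise $\Wel(\Gamma)=0$.
\end{definition}

Theorem \ref{t2} will show that $\Wel(\Gamma)$ does not depend on the root or on the orders.

\section{Tropical limits of signed counts}\label{s2}

\subsection{Spaces of real rational curves}\label{smod}
Here $n$ and $\tau$ are arbitrary. Let $C_{b,k}$ be the space of $b$ distinct points $z_j$ in the upper half-plane and $k$ distinct real points $t_i$, in any order, modulo real translations and positive dilations. Let $C_k$ be the space of $k$ distinct points in $\C$, modulo translations and positive dilations.

For each possible collection of legs of a type, number the ends and choose a real leg as the root. This can be done by (\ref{root}). Place the root at $\infty$, and the other legs at the points of a configuration in $C_{b,k}$. Normalize the configuration so that, together with its conjugate, it has mean $0$ and mean square modulus $1$. If $v_i$ and $v_j$ denote the vectors of the legs, each $c\in\R T$ gives a real map
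\begin{equation}\label{map}
f(z)=c\,\prod_i(z-t_i)^{v_i}\prod_j(z-z_j)^{v_j}(z-\bar z_j)^{\tau v_j}
\end{equation}
of class $\beta$. Let $\M$ be the disjoint union of these spaces $\R T\times C_{b,k}$. The values of $f$ at the marks define a map of manifolds of equal dimension,
\[
\ev:\M\longrightarrow P=(\R T)^r\times T^s .
\]

A rational curve of class $\beta$ which meets $T$ has at most $d$ points outside $T$. Equality means that it meets the toric boundary transversally at smooth points. Curves with $d'<d$ such points depend on $d'+n-3$ parameters, and so they do not pass through a generic configuration. The same count excludes multiple covers. Marked curves with a mark at a multiple point form a subset of positive codimension, and they are excluded as well.

Let $p\in P$ be generic, and let $p^J$ be obtained by conjugating the imaginary points with indices in $J$. It follows that a point of $\bigcup_J\ev^{-1}(p^J)$ is the same as a real rational curve through $p$, together with one of its two halves and a numbering of the ends. Let $1/\psi_0$ be the number of such numberings; it is locally constant on $\M$.

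Write $P$ as the product of its $\Val$-part and its $\Ph$-part. Orient both, and let $\vol$ be the invariant volume form of total mass one on the $\Ph$-part. A {\it sign rule} is an orientation of $\M$ for which the local degree $\deg_f\ev$ at the above points depends only on the curve. The signed count of curves through $p$ is then
\begin{equation}\label{count}
W(p)=\frac12\sum_J\ \sum_{f\in\ev^{-1}(p^J)}\psi_0(f)\deg_f\ev .
\end{equation}
Welschinger's signs for surfaces come from a sign rule \cite{So}, and so do the signs of \cite{Ge}. For spinor states this is Proposition \ref{p2} below.

We use the compactification $\overline C_{b,k}$ of \cite[\S5]{Ko}. It is a compact manifold with corners, and it does not depend on the choice of the root. Its open faces correspond to the types $\Gamma$ with numbered ends, a bounded edge $e$ standing for a cluster of colliding points. The face of $\Gamma$ is $\prod_VC_V$. Here $C_V=C_{b,a-1}$ for a real vertex with $a$ real and $b$ imaginary edges, and $C_V=C_k$ for an imaginary vertex of valency $k+1$. The face is defined locally by the equations $\varrho_e=0$, where $\varrho_e\ge0$ is the size of the cluster of $e$ relative to the next larger cluster.

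In such a chart, the difference of two of the points $t_i,z_j,\bar z_j$ is the product of the $\varrho_e$ over the clusters containing both, times a smooth non-vanishing function. On the face, its argument is that of the corresponding difference in the factor $C_V$ where the two points separate. Put $Z=S\times\overline C_{b,k}$. By (\ref{map}), the map $\phi=\Ph\circ\ev$ extends smoothly to $Z$, and the map $\Lambda=\Val\circ\ev$ has the local form
\begin{equation}\label{local}
\Lambda=A_\Gamma(h,\ell)+(\text{a smooth function on }Z),\qquad h=\Val(c),\quad\ell_e=-\log\varrho_e .
\end{equation}

\subsection{The correspondence theorem in any dimension}
Let $\Gamma$ be rigid, and put $F_\Gamma=S\times\prod_VC_V$. Near this face, $A_\Gamma$ identifies $\M$ with an open subset of $K_\Gamma\times F_\Gamma$. Hence a sign rule orients $F_\Gamma$. Define the {\it weight}
\[
w(\Gamma)=\frac{2^{s-1}}{|\Aut\Gamma|}\int_{F_\Gamma}\phi^*\vol ,
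\]
where $\Aut\Gamma$ is the automorphism group of the type with unnumbered ends.

\begin{theorem}\label{t1}
Let $X$ be a smooth projective real toric variety, assume (\ref{dim}) and (\ref{root}), and fix a sign rule. Let $q$ be generic and $Q$ a sufficiently small ball centered at $q$. Denote by $\langle W\rangle_L$ the mean of $W(p)$, for the Haar measure, over all $p\in P$ with $\Val(p)\in LQ$. Then
\begin{equation}\label{main}
\lim_{L\to\infty}\langle W\rangle_L=2^{-s}\sum_J\ \sum_{\Gamma\ \text{through}\ q^J}w(\Gamma),
\end{equation}
where $\Gamma$ runs over rigid real tropical curves. In particular, if $W(p)$ does not depend on $p$, it equals the right-hand side.

For the standard real structure the right-hand side is $\sum w(\Gamma)$, taken over the rigid curves through $q$. Moreover, $\sum|w(\Gamma)|$ is at most the number $N_\beta$ of irreducible complex rational curves of class $\beta$ through $m$ generic points.
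\end{theorem}

\begin{proof}
{\it Step 1}. Put $g=r\dim N_++sn$. Let $\chi$ be the average over $J$ of the indicator functions of the balls $Q^J$, normalized to have integral one. For a continuous function $\psi$ on the union of the spaces $Z$, put
\[
\Theta_L(\psi)=L^{-g}\int_\M\psi\;\chi(\Lambda/L)\;d\Lambda_1\wedge\dots\wedge d\Lambda_g\wedge\phi^*\vol .
\]
The generic fibres of $\ev$ have bounded cardinality. So the change of variables formula and (\ref{count}) give $\langle W\rangle_L=2^{s-1}\Theta_L(\psi_0)$. We claim that
\begin{equation}\label{lim}
\lim_{L\to\infty}\Theta_L(\psi)=\sum_\Gamma\ \int_{K_\Gamma}\chi\ \cdot\int_{F_\Gamma}\psi\,\phi^*\vol ,
\end{equation}
where $\Gamma$ runs over the rigid types with numbered ends.

\medskip{\it Step 2}. By a partition of unity, we may suppose that $\psi$ has compact support in one chart with coordinates $(\varrho,y)$. For a set $R$ of bounded edges, let $A_R$ be the restriction of the linear map in (\ref{local}) to the variables $h$ and $\ell_R=(\ell_e)_{e\in R}$. It is the map $A_\Gamma$ for the type $\Gamma$ of the face $\{\varrho_R=0\}$. Expanding by means of (\ref{local}), we get
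\[
d\Lambda_1\wedge\dots\wedge d\Lambda_g\wedge\phi^*\vol=\sum_Rdh\wedge d\ell_R\wedge\alpha_R
\]
with smooth forms $\alpha_R$ on the chart. Each term of $\alpha_R$ contains a maximal minor of $A_R$, so that $\alpha_R=0$ unless $A_R$ is injective. If $A_R$ is bijective, then $\alpha_R=\det A_R\cdot\phi^*\vol$. The term of $R$ can be written as
\[
a_R(\varrho,y)\,dh\,d\ell_R\,d\varrho'\,dy,\qquad\varrho'=(\varrho_e)_{e\notin R},
\]
where $\psi a_R$ is bounded and continuous.

Fix $(\varrho',y)$, and substitute $(h,\ell_R)=L\xi$. The factor $\chi(\Lambda/L)$ confines $A_R\xi$ to a set of bounded diameter. Since $A_R$ is injective, the integral over $\xi$, with the factor $L^{-g}$, is $O(L^{\dim N_++|R|-g})$ uniformly in $(\varrho',y)$. It therefore tends to zero unless $A_R$ is bijective. If $A_R$ is bijective, then for almost all $\xi$ we have $\varrho_R\to0$ and $\chi(\Lambda/L)\to\chi(A_R\xi)$. The variables $(\varrho',y)$ range over a bounded set, so dominated convergence gives (\ref{lim}).

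\medskip{\it Step 3}. For small $Q$, each ball $Q^J$ lies either inside or outside each cone $K_\Gamma$. A type has $1/(\psi_0|\Aut\Gamma|)$ different numberings. Hence (\ref{lim}) with $\psi=\psi_0$ gives (\ref{main}). If $\tau=1$, all the $q^J$ coincide.

Finally, if $|\psi|\le1$, the change of variables formula gives $2^{s-1}|\Theta_L(\psi\psi_0)|\le N_\beta$. Take $\psi=\sign w(\Gamma)$ on arbitrarily large compact subsets of the disjoint faces $F_\Gamma$. Then (\ref{lim}) yields the last assertion.
\end{proof}

\begin{remark}
The numbers $W(p)$ are integers. So even without invariance, some generic configuration carries at least as many real curves as the absolute value of the right-hand side of (\ref{main}).
\end{remark}

\subsection{Computation of the weights}
For $z$ in the upper half-plane put
\[
\varphi(z,z')=\arg\frac{z'-z}{z'-\bar z}=\arg(z-z')+\arg(z-\bar z')\pmod{2\pi}.
\]
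{\it Kontsevich's weights} are the integrals of products of the forms $d\varphi/2\pi$ over the components of the spaces $C_{b,k}$. We use the lemma of \cite[\S6.6]{Ko}: for $k\ge3$, the integral over $C_k$ of any product of $2k-3$ forms $d\arg(z_i-z_j)$ is zero.

\begin{proposition}\label{p1}
Let $\Gamma$ be rigid.
\begin{enumerate}
\item The weight $w(\Gamma)$ is a polynomial with rational coefficients in Kontsevich's weights. It vanishes unless all the imaginary vertices are trivalent.
\item Let $\tau=1$. Then $w(\Gamma)=0$ unless every real vertex, with $a$ real branches and $b$ imaginary branches $B$, satisfies
\begin{equation}\label{vert}
a+2b-3=\sum_Bc(B)\le n .
\end{equation}
\item Let $\tau=1$ and $n\le3$. Then $w(\Gamma)=0$ unless $\Gamma$ is simple and $\mu(\Gamma)\ne0$. In that case $\phi^*\vol$ has no zeros on $F_\Gamma$, and $w(\Gamma)=\bar\sigma\,\mu(\Gamma)$, where $\bar\sigma$ is the average of its sign over the components of $F_\Gamma$.
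\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1}. By (\ref{map}), the differentials of the arguments on $F_\Gamma$ are constant linear combinations of invariant forms on $S$ and of forms $d\arg(z-z')$, $d\arg(z-\bar z')$ on the factors $C_V$. Expand $\phi^*\vol$ and apply Fubini's theorem. An imaginary vertex of valency greater than three gives zero by Kontsevich's lemma, and for a trivalent one $C_2$ is a circle. At a real vertex, all these forms are rational combinations of the forms $d\varphi$. This proves (1).

\medskip{\it Step 2}. Let $\tau=1$, and let all the imaginary vertices be trivalent. At a real vertex $V$, let the real branches away from the root have positions $t_i$ and vectors $u_i$, and let the imaginary branches have positions $z_B$. Put
\[
\Phi_B=\sum_iu_i\arg(z_B-t_i)+\sum_{B'\ne B}u_{B'}\,\varphi(z_B,z_{B'}) .
\]
Each imaginary vertex has an angle, the coordinate on its circle $C_2$; give $V$ the angle zero. For a bounded edge $e$ of $B$, let $\vartheta_e$ be the increment of the angle along $e$. By (\ref{map}), the arguments of the marks of $B$ equal $\hat\Phi_B+A_B\vartheta$, up to constants. The arguments of the real marks are locally constant. Integrating over the $\vartheta_e$, we find that the integral of $\phi^*\vol$ over a component of $F_\Gamma$ is
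\begin{equation}\label{fact}
\pm\,2^{-nr}\prod_{V\ \text{real}}I_V,\qquad I_V=\int\bigwedge_{B\ \text{at}\ V}\frac{\Phi_B^*\,\omega_B}{(2\pi)^{c(B)}} .
\end{equation}
The last integral is taken over a component of $C_V$. It vanishes unless the degree of the form equals $\dim C_V=a+2b-3$. Together with (\ref{codim}), this proves (2).

\medskip{\it Step 3}. Let $n\le3$. Since $a\ge1$, condition (\ref{vert}) gives $b\le2$.

Suppose that $b=2$. Then $a\le2$ and $c(B_1)+c(B_2)=a+1$. Each $d\Phi_{B_j}$ involves only $a$ one-forms, so $I_V=0$ unless, say, $c(B_1)=a$ and $c(B_2)=1$. Write $z_j=z_{B_j}$. We have $\varphi(z_2,z_1)=\varphi(z_1,z_2)+2\arg(z_2-\bar z_1)$. So the integrand is a constant multiple of
\[
d\arg(z_1-t_1)\wedge d\varphi(z_1,z_2)\wedge d\Psi ,
\]
where $\Psi$ is a linear combination of $\arg(z_2-t_1)$ and $\arg(z_2-\bar z_1)$. The terms with $t_1$ are absent if $a=1$.

Fix $z_1$ and $t_1$. The half-plane of $z_2$ is a disc with center $z_1$ and polar angle $\varphi(z_1,z_2)$, on which $\Psi$ is bounded and harmonic. The integral of $d\Psi\wedge d\varphi$ over this disc is $2\pi$ times the difference between the boundary mean of $\Psi$ and $\Psi(z_1)$. This difference is zero, and so $I_V=0$.

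If $b=0$, then $a=3$ and $I_V=1$.

If $b=1$, then $a=c+1$, where $c=c(B)$. The case $c=0$ contradicts rigidity, since $V$ could slide along $u_B$ without moving any mark. For $c\ge1$, a component of $C_V$ is an ordered simplex in the coordinates $\theta_i=\arg(z_B-t_i)\in(0,\pi)$, and
\begin{equation}\label{hkr}
\Phi_B^*\,\omega_B=\omega_B(u_1,\dots,u_c)\,d\theta_1\wedge\dots\wedge d\theta_c,
\qquad|I_V|=\frac{|\omega_B(u_1,\dots,u_c)|}{2^c\,c!}.
\end{equation}

\medskip{\it Step 4}. It remains to consider a simple curve with $\mu(\Gamma)\neq0$. By rigidity, every bounded edge has marks on both sides. So an automorphism can only permute equal ends at one vertex. At a trivalent vertex without an imaginary branch, or at an imaginary vertex, equal ends would give a bounded edge with no mark on one side. At a real vertex with an imaginary branch they would give $\mu(\Gamma)=0$. Hence $\Aut\Gamma$ is trivial.

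Let there be $\nu$ real vertices, $\nu'$ of them with an imaginary branch. Then $F_\Gamma$ has $2^{n+\nu-\nu'}\prod c(B)!$ components, and rigidity gives $n+\nu-1=nr+\sum c(B)$. By (\ref{fact}) and (\ref{hkr}),
\[
w(\Gamma)=\bar\sigma\;2^{s-\nu'}\prod_B|\omega_B(u_1,\dots,u_{c(B)})|=\bar\sigma\,\mu(\Gamma).\qedhere
\]
\end{proof}

\section{Spinor states}\label{s3}

\subsection{Framings}\label{sfr}
Let $E$ be a real holomorphic vector bundle of even degree on $\PP^1$. Its real part is trivial. A {\it framing} of $E$ is a stable trivialization of the real part, up to homotopy and constant change of basis. There are two framings. In a direct sum, changing the framing of one summand changes that of the sum.

Let $n=3$, and fix a $\mathrm{Pin}^-$ structure on $\R X$. Let $f$ be a real immersion with normal bundle $N_f\simeq\OO(m-1)\otimes\C^2$, and orient $f^*T\R X$. Along $\R\PP^1$, take the positive frame $(f',e_1,e_2)$, where $e_1$ and $e_2$ span the two summands of $N_f$. For even $m$ these two vectors return with opposite signs, and one closes the loop by a half-turn from $e_1$ towards $e_2$. The {\it spinor state} $\spn(f)$ is $1$ if this framing lifts to a loop in the $\mathrm{Pin}^-$ bundle, and $-1$ otherwise \cite[\S2.2]{W2}. Reversing the orientation multiplies it by $(-1)^{m+1}$.

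A {\it model bundle} is the sheaf generated by $\OO\otimes\C^k$ and the functions
\[
\frac{a_i}{z-x_i},\qquad\frac{b_j}{z-w_j},\qquad\frac{\bar b_j}{z-\bar w_j}.
\]
Here $x_1\le\dots\le x_{2l}$ are real, the $w_j$ are distinct points of the upper half-plane, and the vectors $a_i\in\R^k$, $b_j\in\C^k$ are non-zero. Coinciding $x_i$ must have orthogonal vectors.

A framing of a model bundle is represented by a path in $O(k)$, parametrized by $[-\infty,\infty]$ and with equal endpoints, which at each $x_i$ is multiplied on the left by the reflection along $a_i$. Lift it to $\mathrm{Pin}^-(k)$, where unit vectors have square $-1$, using the jumps $a_i/|a_i|$. Let $\hol=\pm1$ be the ratio of the endpoints of the lift. It distinguishes the two framings.

Below, $H^0$ denotes real sections, and $U(E)\subset H^0(E)$ is the space of sections vanishing at $\infty$. For a model bundle, the coefficients of the above functions identify $U(E)$ with $\R^{2l}\times\prod_j\C$. This defines an orientation $o_{\rm res}$.

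\begin{lemma}\label{l1}
To a globally generated $E$ of even degree and an orientation $o$ of $U(E)$ one can assign a framing $\fr(o)$, so that:
\begin{enumerate}
\item $\fr$ is continuous in families and additive in exact sequences, and $\fr(-o)\ne\fr(o)$;
\item for $\OO(2)$, the orientation $(1,z)$ gives the framing by a section without real zeros;
\item $\hol(\fr(o_{\rm res}))=1$ for every model bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a resolution, functorial and exact in $E$,
\[
0\to U(E)\otimes\OO(-1)\to H^0(E)\otimes\OO\to E\to0 .
\]
The two framings of $\R^2\otimes\OO(-1)$ are given by the two half-turns, and a reflection of $\R^2$ interchanges them. Fix one of them. The space $U(E)$ has the even dimension $\deg E$, so a positive basis of it frames $U(E)\otimes\OO(-1)$. Define $\fr(o)$ by requiring that the sum of the two framings be the constant framing of $H^0(E)\otimes\OO$. If $U(E)=0$, an orientation is a sign, and $\fr(+)$ is the constant framing. Then (1) holds, and we make the initial choice so that (2) holds.

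To prove (3), add trivial summands and deform the data. We may thus suppose that the poles are distinct, that $a_{2i-1}=a_{2i}$, and that different pairs of poles are directed along different basis vectors. This reduces the statement to a line bundle with two poles.

For poles $w,\bar w$, the residue of $(A+Bz)/((z-w)(z-\bar w))$ at $w$ is $(A+Bw)/(w-\bar w)$. So $o_{\rm res}$ is the orientation $(1,z)$, and a section without real zeros has $\hol=1$. For poles $x_1<x_2$, the residues of $(A+Bz)/((z-x_1)(z-x_2))$ have Jacobian $-1/(x_2-x_1)$ with respect to $(A,B)$. So $o_{\rm res}$ is opposite to $(1,z)$, while a section without real zeros has $\hol=-1$. In both cases (3) follows.
\end{proof}

\subsection{The spinor state as a local degree}
The bundle $TX$ is generated by the Lie algebra $N\otimes\C$ of the torus, and, near $D_\rho$, by $v_\rho$ divided by an equation of $D_\rho$. Hence for $f\in\M$ the bundle $E=f^*TX$ is a model bundle, whose poles are the ends with their vectors. The $\mathrm{Pin}^-$ structure of $\R X$ assigns to the framings of $E$ the values $\eps(f)\hol$, where $\eps(f)=\pm1$ is locally constant on $\M$.

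Fix an invariant orientation of $\R T$. On a component of $\M$, let the real legs other than the root be $t_1<\dots<t_k$. Orient $C_{b,k}$ by a form $\Omega$ such that
\[
dt_1\wedge\dots\wedge dt_k\wedge\prod_jd^2z_j=(\text{translation})\wedge(\text{dilation})\wedge\Omega ,
\]
and orient $\R T\times C_{b,k}$ as a product. Orient $P$ by taking the factors $\R T$ in the order of the real marks along the line, and the factors $T$ with their complex orientation. Let $\deg^0_f$ be the local degree of $\ev$ for these orientations.

\begin{proposition}\label{p2}
Let $n=3$, and let $f\in\M$ be a regular point of $\ev$. Orient $f^*T\R X$ by the orientation of $\R T$ on the arc that follows the root. Then
\[
\spn(f)=(-1)^{r(r-1)/2}\,\eps(f)\,\deg^0_f .
\]
In particular, spinor states come from a sign rule if $m$ is odd or $\R X$ is oriented.
\end{proposition}

\begin{proof}
The kernel of $d\ev$ contains the sections of the normal sheaf that vanish at the marks. Regularity therefore implies that $f$ is an immersion with $N_f\simeq\OO(m-1)\otimes\C^2$; cf. \cite[Lemma 1.3]{W2}. Change the coordinate on $\PP^1$ so that the real legs are $t_1<\dots<t_{k+1}$, the last one being the root. The number of real ends is even, and so $k\equiv r-1\pmod2$.

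\medskip{\it Step 1}. Write $N_f$ as a model bundle with $m-1$ auxiliary real points, each carrying two poles with the vectors $e_1,e_2$. The half-turn from $e_1$ towards $e_2$ lifts to $e_1e_2=(e_2e_1)^{-1}$, and $(e_2e_1)^2=-1$. Hence Welschinger's framing of $N_f$ has $\hol=(-1)^{\lfloor(m-1)/2\rfloor}$. By Lemma \ref{l1}, it equals $\fr\bigl((-1)^{\lfloor(m-1)/2\rfloor}o_{\rm res}\bigr)$. The tangent framing of $T\PP^1$ corresponds to the orientation $(\partial_z,z\partial_z)$.

For each bundle in the sequence $0\to T\PP^1\to E\to N_f\to0$, orient $H^0$ as the fibre at $\infty$ followed by $U$. Use $o_{\rm res}$ for $E$ and for $N_f$. Let $o_1$ be the quotient orientation of $H^0(E)/H^0(T\PP^1)$, and $o_2$ the orientation of $H^0(N_f)$ just defined. All the spaces $U$ have even dimension. So Lemma \ref{l1} gives
\[
\spn(f)=(-1)^{\lfloor(m-1)/2\rfloor}\,\eps(f)\,[o_1:o_2],
\]
where the bracket is the sign comparing two orientations.

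The orientation $o_2$ of $H^0(\OO(m-1))\otimes\R^2$ is given by the vectors $g_1e_1,g_1e_2,g_2e_1,g_2e_2,\dots$ for any basis $g_1,g_2,\dots$. Let $o_3$ be the orientation given by evaluation at the marks. At an imaginary mark, the basis $(e_1,e_2,ie_1,ie_2)$ is negative for the complex orientation. Hence $[o_2:o_3]=(-1)^s$, and
\[
\spn(f)=(-1)^{\lfloor(r-1)/2\rfloor}\,\eps(f)\,[o_1:o_3].
\]

\medskip{\it Step 2}. The number $[o_1:o_3]$ is the sign of the isomorphism
\[
d\ev:\ \Bigl(H^0(E)\oplus\bigoplus_yT_y\PP^1\Bigr)\Big/H^0(T\PP^1)\longrightarrow\bigoplus_yE_y ,
\]
where $y$ runs over the marks, the real ones in increasing order. The residues are the negatives of the velocities of the ends. So the numerator is oriented by $c\in\R T$, then the real ends, then the real marks, and then the complex coordinates.

Sorting the real legs gives a factor $-1$ for each real end to the right of a real mark. Passing from the orientations of the $E_y$ to that of $\R T$ gives a factor $-1$ for each real end to the left of a real mark. These factors cancel, since the number of real ends is even.

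Moving $dt_{k+1}$ to the front gives $(-1)^{k+3}$. A vector field $\xi$ acts on the legs with velocity $-\xi$, which gives one more factor $-1$. After $t_{k+1}$ is fixed and sent to $\infty$, the remaining quotient is the one that defines $\Omega$. Thus $[o_1:o_3]=(-1)^{r-1}\deg^0_f$. It remains to note that $\lfloor(r-1)/2\rfloor+r-1\equiv r(r-1)/2\pmod2$.
\end{proof}

\section{The correspondence theorem for threefolds}\label{s4}

\subsection{Calculation of the Welschinger invariant}
Let $n=3$ and $\tau=1$, and let $\R X$ be orientable. The orthants of $\R T$ are indexed by $N/2N$. Crossing $\R D_\rho$ adds $v_\rho$ to the index and changes the logarithmic trivialization of $T\R X$, up to homotopy, by the reflection along $v_\rho$. Orient $\R T$ by means of $\Val$. Multiplying this orientation by $(-1)^{\lambda(x)}$ on the orthant $x$, we obtain an orientation of $\R X$.

Next we fix a $\mathrm{Pin}^-$ structure, and hence a Spin structure. Let $G$ be the group generated by the $\gamma_i$. It maps onto $N/2N$ with kernel $\{\pm1,\pm\gamma\}$, and $\gamma^2=1$. So $Y=\{1,\gamma\}\backslash G$ is a double cover of the set of orthants. Over the orthant $x$, take the trivial bundle with fibre $Y_x\times_{\pm1}\mathrm{Pin}^-(3)$. Across a divisor $\R D_\rho$ of colour $i$, glue by
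\[
(y,g)\longmapsto\Bigl(y\gamma_i,\ \frac{v_\rho}{|v_\rho|}\,g\Bigr).
\]
Crossing twice gives the identity. Two divisors that meet have different colours. So the gluing is consistent around their intersection: the two $\gamma_i$ anticommute, and so do the two vectors, once the metric is deformed to make them orthogonal. The structure then extends over the finitely many fixed points of the torus.

Let a curve $f$ start, after the root, in the orthant $x$, and let its real ends give the product $\eps\gamma^\delta$ as in section \ref{swel}. Each $\gamma_i$ anticommutes with $\gamma$, and hence
\begin{equation}\label{epsf}
\eps(f)=(-1)^{\delta\lambda(x)}\,\eps .
\end{equation}
The group $H^1(\R X;\Z/2)$ is spanned by the classes dual to the $\R D_\rho$ \cite{DJ}. So another Spin structure, or the other orientation, changes all the spinor states in the class $\beta$ by a common sign.

\begin{theorem}\label{t2}
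Let $X$ be a smooth projective toric threefold with the standard real structure and orientable real part, and assume (\ref{dim}) and (\ref{root}). Count curves with their spinor states for the above orientation and Spin structure. Then $w(\Gamma)=\Wel(\Gamma)$ for every rigid $\Gamma$. Hence, for every generic $q\in(\R^3)^{r+s}$,
\[
\lim_{L\to\infty}\langle W\rangle_L=\sum_\Gamma\Wel(\Gamma),
\]
where $\Gamma$ runs over the simple curves through $q$. If $X$ is Fano, then
\[
W_s(X,\beta)=\sum_\Gamma\Wel(\Gamma).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{t1} and Propositions \ref{p1} and \ref{p2}, it suffices to compute $\bar\sigma$ for a simple curve with $\mu(\Gamma)\ne0$. Take a real end as the root. A component of $F_\Gamma$ is given by the starting orthant $x$ and by an order of the children at each real vertex. Its sign is the spinor state of the nearby curves.

\medskip{\it Step 1}. We show that near such a component $\deg_f^0=(-1)^\kappa\sign D$. On the face the Jacobian matrix is block triangular, so the smooth term in (\ref{local}) can be ignored.

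In the source, write $dt_1\wedge\dots\wedge dt_k$ as $dt_1$ times the differentials of the gaps $t_{i+1}-t_i$. Each gap separates two consecutive children of one vertex. At a vertex with three children, bring its second gap next to its first. In total this gives the factor $(-1)^\kappa$.

By a triangular change of coordinates, the gaps of a vertex $V$ and its point $z_B$ become the coordinates of the configuration at $V$ modulo translation. Let $\eta_V$ be the logarithm of the size of this configuration. The block of $V$ is $d\eta_V$ if there is no imaginary branch. Otherwise it is a positive multiple of $d\eta_V\wedge\alpha_V$, where $\alpha_V=d\theta_1\wedge\dots\wedge d\theta_c$ in the notation of (\ref{hkr}). The blocks of the vertices with one or three children have even degree. So all the blocks can be put in the order $V_1,\dots,V_\nu$ without a further sign.

The remaining coordinates are the numbers $-\ell_e+i\vartheta_e$ for the bounded imaginary edges, with their complex orientation. Passing to the quotient by dilations amounts to setting $\eta_1=0$ and deleting $d\eta_1$. Finally, $\Val(c)$ may be replaced by $h(V_1)$.

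In the target, a real mark at $V$ gives the form $h(V)^*\omega_V$. The real marks come in the same order as their vertices. For an imaginary branch $B$ at $V$, the logarithms of its marks are, up to constants,
\[
-\hat h(V)+i\hat\Phi_B+A_B(-\ell+i\vartheta).
\]
After a real linear change of coordinates, the complex variables $-\ell_e+i\vartheta_e$ cancel against the source. There remain the coordinates $\xi_j(-h(V)+i\Phi_B)$, where $\omega_V=\xi_1\wedge\dots\wedge\xi_c$. Their complex orientation is
\[
(-1)^{c(c+1)/2}\,h(V)^*\omega_V\wedge\Phi_B^*\,\omega_V .
\]
By (\ref{norm}) and (\ref{hkr}), this is a positive multiple of $h(V)^*\omega_V\wedge\alpha_V$. These blocks have even degree, so the target blocks can also be put in the order $V_1,\dots,V_\nu$.

Now move all the $\alpha_V$ to the right, in the source and in the target. For a vertex with two children, $\alpha_V$ is even. The other vertices come last, and for them both $d\eta_V$ and $\omega_V$ are odd. So the two resulting signs agree, and the comparison of what is left is the definition of $D$.

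By Proposition \ref{p2} and (\ref{epsf}), the sign of the component is therefore
\begin{equation}\label{comp}
(-1)^{(\delta+m+1)\lambda(x)}\,\sigma ,
\end{equation}
where $\sigma$ is given by (\ref{sigma}) for the chosen orders.

\medskip{\it Step 2}. Let $B$ be a child of a real vertex, or $\Gamma$ without the root. Reflect the cluster of $B$ in the vertical line midway between its extreme real points. This gives an involution on the components of $F_\Gamma$, which reverses the order at every vertex of $B$. We compute its effect on the sign by means of Proposition \ref{p2}.

Let $B$ have $a$ real ends, $a_i$ of them of colour $i$, and $p$ imaginary ends. In the source, the order of $a+r_B-1$ gaps is reversed, and $p+s_B$ complex coordinates are reflected. In the target, the order of $r_B$ real marks is reversed, and $3s_B$ arguments change sign up to constants. The map $A_\Gamma$ does not change. The product of the $\gamma_i$ changes sign once for each pair of real ends of different colours. So the exponent of $-1$ is
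\[
\binom{a+r_B-1}2+p+4s_B+\binom{r_B}2+\binom a2-\sum_i\binom{a_i}2
\equiv(d_B+1)(r_B+1)+\sum_i\binom{d_i(B)}2\pmod2 .
\]
If (\ref{par}) fails for some $B$, the signs cancel in pairs, and $w(\Gamma)=0=\Wel(\Gamma)$.

From now on suppose that (\ref{par}) always holds. Reflecting a branch and then each of its children, we see that the sign does not change when the order at one vertex is reversed.

For $B$ equal to $\Gamma$ without the root, we have $d_B=2m-1$, and exactly $1+2\delta$ of the numbers $d_i(B)$ are odd. Since $\binom j2\equiv\lfloor j/2\rfloor\pmod2$, condition (\ref{par}) says that $m-1-\delta$ is even. So the sign (\ref{comp}) does not depend on $x$.

\medskip{\it Step 3}. It remains to transpose two adjacent children at a vertex with three children $B_1,B_2,B_3$. First we note that a real branch of a simple curve satisfies
\[
c(B)=2(r_B+2s_B)+1-d_B .
\]
This holds for legs. An imaginary branch with $p$ ends has $c(B)=2s_B+1-p$, since it is trivalent. The general case follows by induction, because $c(B)+1$ is the sum of the numbers $c$ of the branches that follow the first vertex of $B$.

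By (\ref{codim}) we have $c(B_j)=0$, and so $d_{B_j}\equiv2r_{B_j}+1\pmod4$. By (\ref{par}), the number of odd $d_i(B_j)$ is then one for even $r_{B_j}$ and three for odd $r_{B_j}$. Let $i_j$ be the colour whose parity differs from the other three. Then the number
\[
e_{jk}=r_{B_j}+r_{B_k}+\sum_id_i(B_j)\,d_i(B_k)
\]
is odd if and only if $i_j=i_k$. Condition (\ref{par}) for the branch formed by the vertex and everything that follows it says that $e_{12}+e_{13}+e_{23}$ is even. The number of equal pairs among three colours is $0$, $1$, or $3$. Hence the $i_j$ are distinct, and all the $e_{jk}$ are even.

Now translate the cluster of $B_j$ past the adjacent cluster of $B_k$. By (\ref{hkr}), the Jacobian keeps its sign if the coordinates are listed in a fixed order. Let $a$ and $a'$ be the numbers of real ends of these two branches; both are odd. The orientation of the source changes by $(-1)^{(a+r_{B_j})(a'+r_{B_k})}$, and that of the target by $(-1)^{r_{B_j}r_{B_k}}$. The sign $\eps$ changes by $-1$ to the power $aa'+\sum_id_i(B_j)d_i(B_k)$. The total factor is $(-1)^{e_{jk}}=1$.

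Thus all the components have the sign $\sigma(\Gamma)$, and $w(\Gamma)=\sigma(\Gamma)\mu(\Gamma)$.
\end{proof}

\begin{remark}
If $\R X$ is not orientable and $m$ is odd, the computation of $\deg_f^0$ in Step 1 still applies. So $w(\Gamma)$ is $\mu(\Gamma)$ times the average of the signs $(-1)^{r(r-1)/2+\kappa}\eps(f)\sign D$ over the finitely many orthants and orders. We make no assertion about the invariance of $W(p)$ in this case.
\end{remark}

\subsection{Example: lines and twisted cubics}
Let $X=\PP^3$. Its rays are the basis vectors $v_1,v_2,v_3$ and $v_4=-v_1-v_2-v_3$, and $v_i$ has colour $i$. In degrees one and three we have $N_\beta=1$. By Theorem \ref{t1}, it is then enough to find one curve with non-zero Welschinger number.

For lines with $s=1$, take one real vertex with an imaginary mark, the children $v_1,v_2,v_3$, and the root $v_4$. Here $\mu=\eps=D=1$ and $\kappa=0$, and so the invariant is $1$.

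For cubics with $s=3$ and $r=0$, take a chain of real vertices $V_1,\dots,V_4$, with the root $v_4$ attached to $V_4$. Each imaginary branch is an end with a mark attached to it. In the table, $B_j$ consists of $V_j$ and everything that follows it.
\[
\begin{array}{c|c|c|c|c|c}
 &\text{children}&\text{imaginary end}&u_{B_j}&\omega_{V_j}&(d_i(B_j))\\ \hline
V_1&v_1,\ v_2&v_3&(1,1,2)&-dx\wedge dy&(1,1,2,0)\\
V_2&B_1,\ v_4&v_1&(2,0,1)&-dy\wedge dz&(3,1,2,1)\\
V_3&B_2,\ v_4&\text{none}&(1,-1,0)&1&(3,1,2,2)\\
V_4&B_3,\ v_3&v_2&(1,1,1)&dz\wedge dx&(3,3,3,2)
\end{array}
\]
Condition (\ref{par}) holds in every row. One finds $\mu=1$, $\kappa=0$, and $D=1$. The real ends give $\gamma_1\gamma_2\gamma_4\gamma_4\gamma_3\gamma_4=-\gamma$. Hence the invariant is $-1$, in agreement with \cite{BG}.

\begin{thebibliography}{FOOO}

\bibitem[AB]{AB} H. Arg\"uz and P. Bousseau, \emph{Real log curves in toric varieties, tropical curves, and log Welschinger invariants}, arXiv:2004.05124.

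\bibitem[Bl]{Bl} T. Blomme, \emph{A tropical computation of refined toric invariants}, arXiv:2001.09305.

\bibitem[BG]{BG} E. Brugall\'e and P. Georgieva, \emph{Pencils of quadrics and Gromov--Witten--Welschinger invariants of $\C P^3$}, Math. Ann. \textbf{365} (2016), 363--380.

\bibitem[BM]{BM} E. Brugall\'e and G. Mikhalkin, \emph{Enumeration of curves via floor diagrams}, C. R. Math. Acad. Sci. Paris \textbf{345} (2007), 329--334.

\bibitem[CZ]{CZ} X. Chen and A. Zinger, \emph{WDVV-type relations for disk Gromov--Witten invariants in dimension 6}, Math. Ann. \textbf{379} (2021), 1231--1313.

\bibitem[DJ]{DJ} M. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. \textbf{62} (1991), 417--451.

\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/International Press, 2009, Chapter 8.

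\bibitem[GMS]{GMS} A. Gathmann, H. Markwig, and F. Schroeter, \emph{Broccoli curves and the tropical invariance of Welschinger numbers}, Adv. Math. \textbf{240} (2013), 520--574.

\bibitem[Ge]{Ge} P. Georgieva, \emph{Open Gromov--Witten disk invariants in the presence of an anti-symplectic involution}, Adv. Math. \textbf{301} (2016), 116--160.

\bibitem[JMPR]{JMPR} A. Jaramillo Puentes, H. Markwig, S. Pauli, and F. R\"ohrle, \emph{Quadratically enriched plane curve counting via tropical geometry}, preprint, 2025.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem[MR]{MR} T. Mandel and H. Ruddat, \emph{Tropical quantum field theory, mirror polyvector fields, and multiplicities of tropical curves}, Int. Math. Res. Not. (2023), no. 4.

\bibitem[Mi1]{Mi} G. Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\R^2$}, J. Amer. Math. Soc. \textbf{18} (2005), 313--377.

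\bibitem[Mi2]{Mi2} G. Mikhalkin, \emph{Quantum indices and refined enumeration of real plane curves}, Acta Math. \textbf{219} (2017), 135--180.

\bibitem[Ng]{Ng} T. N. A. Nguyen, \emph{Gromov--Witten and Welschinger invariants of del Pezzo varieties}, \'Epijournal G\'eom. Alg\'ebrique \textbf{10} (2026), Article 4.

\bibitem[NS]{NS} T. Nishinou and B. Siebert, \emph{Toric degenerations of toric varieties and tropical curves}, Duke Math. J. \textbf{135} (2006), 1--51.

\bibitem[Sh1]{Sh1} E. Shustin, \emph{A tropical calculation of the Welschinger invariants of real toric Del Pezzo surfaces}, J. Algebraic Geom. \textbf{15} (2006), 285--322; arXiv:math/0406099.

\bibitem[Sh2]{Sh2} E. Shustin, \emph{Welschinger invariants of toric Del Pezzo surfaces with non-standard real structures}, arXiv:math/0605697.

\bibitem[SS]{SS} E. Shustin and U. Sinichkin, \emph{Refined enumerative invariants and mixed Welschinger invariants}, arXiv:2603.11209.

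\bibitem[So]{So} J. Solomon, \emph{Intersection theory on the moduli space of holomorphic curves with Lagrangian boundary conditions}, Ph.D. thesis, MIT, 2006; arXiv:math/0606429.

\bibitem[W1]{W1} J.-Y. Welschinger, \emph{Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry}, Invent. Math. \textbf{162} (2005), 195--234.

\bibitem[W2]{W2} J.-Y. Welschinger, \emph{Spinor states of real rational curves in real algebraic convex 3-manifolds and enumerative invariants}, Duke Math. J. \textbf{127} (2005), 89--121.

\end{thebibliography}

\end{document}
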